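# Beating Nisan's generator for branching programs of small width

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an explicit pseudorandom generator for length-$n$ read-once branching programs of width up to $(\log n)^{0.99}$, with error $1/\mathrm{poly}(n)$ and seed length $O(\log^2 n/\log\log n)$. The programs need not be regular or reversible. Previously, seed length $o(\log^2 n)$ was open even for width 4, constant error, and hitting sets.

## 1. Introduction

Logarithms are base 2. A *program* of width $w$ and length $R$ over an alphabet $\Sigma$ consists of maps $\delta_1,\dots,\delta_R:[w]\times\Sigma\to[w]$ and a set of accepting states. It starts in state 1, reads $y\in\Sigma^R$ from left to right, and outputs 1 if it ends in an accepting state and 0 otherwise. A map $G:\{0,1\}^s\to\{0,1\}^n$ is an *$\varepsilon$-PRG for width $w$* if
$$|\mathbb E f(G(U_s))-\mathbb E f(U_n)|\le\varepsilon$$
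for every binary program $f$ of width $w$ and length $n$.

### Previous results

Nisan [Nis92] achieved seed length $O(\log n\cdot\log(nw/\varepsilon))$, as did Impagliazzo, Nisan and Wigderson [INW94]. The improvements in [NZ96, Arm98] apply when the width is superpolynomial in $n$. At small width, better bounds were known only in special cases, such as these.

| Programs | Seed length | Source |
|---|---|---|
| width 2 | $O(\log(n/\varepsilon))$ | Saks–Zuckerman, see [BDVY13] |
| width 3 | $\tilde O(\log n\cdot\log(1/\varepsilon))$ | [MRT19] |
| regular | $O(\log n\,(\log\log n+\log(w/\varepsilon)))$ | [BRRY14] |
| permutation | $O(\log n\cdot\log(w/\varepsilon))$ | [CDG26], following Koucký–Nimbhorkar–Pudlák, De, and Steinke |
| products over a fixed $p$-group | $O(\log(n/\varepsilon))$ | [LV25] |

For width 4, no explicit PRG, weighted PRG or hitting set generator with seed length $o(\log^2n)$ was known [DH25]. At error $1/n$, no such PRG was known even for width 3 or for constant-width permutation programs [DH25]. Forbes and Kelley [FK18] point out that even seed length $O(\log^2n/\log\log n)$ for constant width is open. The 2026 papers [CCDKT26, CDG26] still report the $\log^2 n$ barrier as unbroken. The recently announced proof of $\mathsf L=\mathsf{BPL}$ [OAI26] does not proceed by constructing a PRG (see [CDG26]), and we do not use it.

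### New results

**Theorem 1.** Fix $\gamma\in(0,1)$. For all $n\ge4$, $0<\varepsilon\le 1/2$ and $2\le w\le(\log n)^{1-\gamma}$, there is an $\varepsilon$-PRG for width $w$ and length $n$ with seed length
$$O_\gamma\!\left(\frac{\log n\cdot\log(n/\varepsilon)}{\log\log n}\right).$$
Each output bit is computable from the seed and its position in time $\mathrm{poly}(\log(n/\varepsilon))$.

This improves Nisan's bound by a factor of $\log\log n$ for every constant width and every error. It gives seed length $o(\log^2 n)$ in each of the open cases listed above. It does not cover polynomial width.

Theorem 1 follows from a more general statement in which the seed has two parts.

**Theorem 2.** Fix $C\ge1$. Let $1\le q\le\log n$ be an integer, let $2\le w\le2^{Cq}$, and let $0<\varepsilon\le1/2$. There is a map $G(h,\sigma)\in\{0,1\}^n$ with
$$|h|=O_C\!\left(\frac{\log(n/\varepsilon)}{q}\,\bigl(\log n+4^qw\log w\bigr)\right),\qquad |\sigma|=O_C\!\left(\frac{\log n\cdot\log(n/\varepsilon)}{q}\right),$$
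such that $G(h,\cdot)$ is an $\varepsilon$-PRG for width $w$ for all but an $\varepsilon$ fraction of the strings $h$. Each output bit is computable in time $\mathrm{poly}(|h|+|\sigma|)$.

*Proof of Theorem 1.* Apply Theorem 2 with error $\varepsilon/2$, $q=\lceil(\gamma/4)\log\log n\rceil$ and $C=4/\gamma$. Then $w\le\log n\le2^{Cq}$, and
$$4^qw\log w\le4(\log n)^{1-\gamma/2}\log\log n=O_\gamma(\log n).$$
Use $(h,\sigma)$ as the seed. Bad strings $h$ add at most $\varepsilon/2$ to the error. ∎

### Ideas and their sources

Our approach has a parallel in the singular-value (SV) approximation of Ahmadinejad, Peebles, Pyne, Sidford and Vadhan [APPSV23]. They strengthen spectral approximation so that it survives multiplication by arbitrary bounded matrices, and therefore survives products. They then approximate long walks by repeatedly squaring and sparsifying.

We use a black-box notion of approximation, the *local table*. Any few rows of such a table look jointly random to programs, and this survives the insertion of bounded matrices between them. Local tables can be composed, which squares the row length (Lemma 4). They also allow each layer of a program to be sparsified to very few symbols (Lemma 6). The sparsification error is measured by a variance that resembles the SV error form $I-M^{\top}M$ and telescopes along a product (Lemma 5). We prove these lemmas directly.

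Let $k\approx\log(n/\varepsilon)$. Nisan's generator pays about $k$ bits for each doubling of the length. When rows have length $2^q$, there are so few local tests that one short random string $h$ describes a table with an $O(k)$-bit seed that fools all of them. The same $h$ can therefore be used throughout the recursion, and we pay $O(k)$ fresh bits for every $q$ doublings. The main work is to compose these tables while losing only a constant factor in the error exponent overall.

Several ideas are borrowed. Expansion (3) below and its second-moment analysis adapt Forbes and Kelley [FK18]. Alphabet reduction through tables of limited independence appears in [GKM18], and alternating length and alphabet reductions appear in [CW25]. Using extractors as samplers is due to Zuckerman [Zuc97]. Reusing one long string with fresh short seeds goes back to [NZ96].

### Results used without proof

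**Fact A** [GUV09]. For all positive integers $m,K$ and $H\ge2m$, there is a polynomial-time map
$$\mathrm{Ext}:\{0,1\}^H\times\{0,1\}^{O(K+\log H)}\to\{0,1\}^m$$
such that $\mathrm{Ext}(X,U)$ is within statistical distance $2^{-K}$ of uniform whenever $X$ has min-entropy at least $2m$ and the seed $U$ is uniform and independent of $X$.

**Fact B** [NN93, AGHP92]. For all $N,m$ and $\eta>0$, a seed of $O(m+\log N+\log(1/\eta))$ bits generates $N$ bits, any $m$ of which are jointly within statistical distance $\eta$ of uniform. Each bit is computable in time polynomial in the seed length.

## 2. Local tables

From now on all programs have width $w$.

A *table* is a random function $T:\mathcal X\to\Sigma^R$. Its values $T(x)$ are its *rows*. We write $U$ for a uniformly random table of the appropriate shape. A *$t$-test* is a function
$$\varphi(T)=\prod_{j=1}^s f_j(T(x_j)),$$
where $0\le s\le t$, the indices $x_j$ are distinct, and each $f_j$ is a program of length $R$ over $\Sigma$.

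**Definition.** A table $T$ is *$(t,\varepsilon)$-local* if $|\mathbb E\varphi(T)-\mathbb E\varphi(U)|\le\varepsilon$ for every $t$-test $\varphi$.

A function $\Phi$ has *$t$-weight at most $W$* if it is a real linear combination of $t$-tests whose coefficients have absolute sum at most $W$. For such a function and a $(t,\varepsilon)$-local table $T$,
$$|\mathbb E\Phi(T)-\mathbb E\Phi(U)|\le W\varepsilon. \tag{1}$$

**Composition.** Take two independent tables, an *outer* table $V:\mathcal X\to\Gamma^R$ and an *inner* table $T:\mathcal X\times[R]\times\Gamma\to\Sigma^{R'}$. Define $T\circ V:\mathcal X\to\Sigma^{RR'}$ by concatenation:
$$(T\circ V)(x)=T(x,1,V(x)_1)\;T(x,2,V(x)_2)\cdots T(x,R,V(x)_R).$$

Throughout Sections 2–4, $V$ is $(t,\varepsilon_{\rm out})$-local, $D=|\Gamma|$, $d\ge1$ is an integer, and
$$\Lambda\ge\max\{1,\ tR/d\}.$$

### Reduction to a matrix product

Fix a $t$-test $\varphi$ for $T\circ V$, with $s\ge1$ factors $f_j$ at indices $x_j$. Cut each $f_j$ into $R$ segments of length $R'$. Number all these segments $p=1,\dots,N$ in order, where $N=sR\le tR$. If $p$ is segment $l$ of $f_j$, put $z_p=(x_j,l)$. The $z_p$ are distinct.

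For $y\in\Sigma^{R'}$, define a $w\times w$ zero-one matrix $B_p(y)$ as follows.

- If $l<R$, then $B_p(y)_{uv}=1$ exactly when the segment takes state $u$ to state $v$ on input $y$.
- If $l=R$, then $B_p(y)_{uv}=1$ exactly when $v=1$ and the segment takes $u$ to an accepting state on input $y$.

Each row of $B_p(y)$ contains at most one 1. Each entry, as a function of $y$, is computed by a program. When the segments receive inputs $y_1,\dots,y_N$, the value of $\varphi$ is $(B_1(y_1)\cdots B_N(y_N))_{11}$. Put
$$M_p=\mathbb E_yB_p(y),\qquad \widehat M_p=\frac1D\sum_{a\in\Gamma}B_p(T(z_p,a)),\qquad \Delta_p=\widehat M_p-M_p,$$
where $y$ is uniform, and put
$$F(T)=(\widehat M_1\cdots\widehat M_N-M_1\cdots M_N)_{11}.$$

**Lemma 3.** $|\mathbb E\varphi(T\circ V)-\mathbb E\varphi(U)|\le\varepsilon_{\rm out}+|\mathbb EF(T)|$.

*Proof.* Fix $T$. Then $f_j((T\circ V)(x_j))$ is a program over $\Gamma$ applied to the row $V(x_j)$. On reading $a$ at step $l$, this program runs segment $l$ of $f_j$ on $T(x_j,l,a)$. So $\varphi(T\circ V)$ is a $t$-test of $V$.

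Its expectation over $V$ is therefore within $\varepsilon_{\rm out}$ of its expectation over a uniform outer table, which is $(\widehat M_1\cdots\widehat M_N)_{11}$. Average over $T$ and use $\mathbb E\varphi(U)=(M_1\cdots M_N)_{11}$. ∎

We record three observations.

First, let $\|\cdot\|$ denote the maximum absolute row sum of a matrix. This norm is submultiplicative, and $B_p(y)$, $M_p$ and $\widehat M_p$ have norm at most 1. When $T$ is uniform, the $\Delta_p$ are independent and have mean zero.

Second, since $N\le\Lambda d$, every integer $m\ge d$ satisfies
$$\sum_{j\le m}\binom Nj\le\Lambda^m(1+1/\Lambda)^N\le(3\Lambda)^m. \tag{2}$$

Third, for nonempty $S\subseteq[N]$, let $X_p=\Delta_p$ if $p\in S$ and $X_p=M_p$ otherwise. Put $P_S=X_1\cdots X_N$ and $Q_S=X_{\min S}\cdots X_N$. For every $m\ge1$,
$$F(T)=\sum_{1\le|S|<m}(P_S)_{11}+\sum_{|S|=m}\bigl(\widehat M_1\cdots\widehat M_{\min S-1}\,Q_S\bigr)_{11}. \tag{3}$$
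To see this, expand $\prod_p(M_p+\Delta_p)$ and group the subsets of size at least $m$ by their $m$ largest elements.

## 3. The product lemma

The next lemma shows that the inner table needs to be good on only $2d$ rows at a time, although the test reads up to $tR$ of its rows.

**Lemma 4.** If $T$ is $(2d,\varepsilon_{\rm in})$-local, then $T\circ V$ is $(t,\varepsilon')$-local, where
$$\varepsilon'=\varepsilon_{\rm out}+(9\Lambda w^2)^{2d}\,(\varepsilon_{\rm in}+D^{-d}).$$

*Proof.* We bound $|\mathbb EF(T)|$ using (3) with $m=2d$.

Each entry of $\Delta_p$ has the form
$$(\Delta_p)_{uv}=\frac1D\sum_a g(T(z_p,a))-\mu,$$
where $g$ is a program and $\mu\in[0,1]$. So it has 1-weight at most 2. Its square has 2-weight at most 4, because terms that use the same row twice simplify by $g^2=g$. Different values of $p$ use disjoint sets of rows. Hence, when we multiply such functions for distinct $p$, the weights multiply and the numbers of rows add.

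*The first sum in (3).* The entry $(P_S)_{11}$ is a combination of at most $w^{2|S|}$ products $\prod_{p\in S}(\Delta_p)_{u_pv_p}$. The coefficients lie in $[0,1]$ and do not depend on $T$. So for $1\le |S|<2d$, this entry has $2d$-weight at most $(2w^2)^{2d}$. Its mean under a uniform table is zero. By (1) and (2), the expectation of the first sum has absolute value at most
$$(6\Lambda w^2)^{2d}\varepsilon_{\rm in}. \tag{4}$$

*The second sum in (3).* For every value of $T$, its absolute value is at most
$$\sum_{|S|=2d}\prod_{p\in S}\|\Delta_p\|\ \le\ \Bigl(\sum_{|S|=d}\prod_{p\in S}\|\Delta_p\|\Bigr)^2\ \le\ (3\Lambda w)^d\sum_{|S|=d}\prod_{p\in S}\|\Delta_p\|_{\rm F}^2 .$$
The last step uses Cauchy–Schwarz, (2), and $\|\Delta\|^2\le w\|\Delta\|_{\rm F}^2$, where $\|\cdot\|_{\rm F}$ is the Frobenius norm.

Under a uniform table,
$$\mathbb E\|\Delta_p\|_{\rm F}^2=\frac1D\sum_{u,v}(M_p)_{uv}\bigl(1-(M_p)_{uv}\bigr)\le\frac wD.$$
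For $|S|=d$, the function $\prod_{p\in S}\|\Delta_p\|_{\rm F}^2$ therefore has uniform mean at most $(w/D)^d$. It also has $2d$-weight at most $(4w^2)^d$. By (1) and (2), the expected absolute value of the second sum is at most
$$(3\Lambda)^{2d}w^d\bigl((w/D)^d+(4w^2)^d\varepsilon_{\rm in}\bigr)\le(6\Lambda w^2)^{2d}(D^{-d}+\varepsilon_{\rm in}). \tag{5}$$

Add (4) and (5), use $2\cdot6^{2d}\le9^{2d}$, and apply Lemma 3. ∎

The bound is linear in $\varepsilon_{\rm in}$, and the hypothesis and conclusion concern the same width $w$. Both facts are needed when we iterate the lemma.

## 4. The sparsification lemma

Lemma 4 is useful only when $D$ exceeds a power of $\Lambda w$. We also need to replace the alphabet of each layer by a much smaller sample. For this we use a variance bound that does not depend on the length or the width. Define the vectors
$$H_p=\sum_{|S|=d,\ \min S=p}Q_S\,e_1\in\mathbb R^w,$$
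where $e_1$ is the first standard basis vector.

**Lemma 5.** If $T$ is uniform, then $\mathbb E[(H_p)_u^2]\le D^{-d}$ for all $p\in[N]$ and $u\in[w]$.

*Proof.* Squares of vectors are taken coordinatewise. Each row of $B_p(y)$ has at most one 1, so $(B_p(y)\xi)^2=B_p(y)\xi^2$ for every $\xi\in\mathbb R^w$. The matrix $\widehat M_p$ is an average of $D$ independent copies of $B_p(y)$. Therefore
$$D\cdot\mathbb E[(\Delta_p\xi)^2]=M_p\xi^2-(M_p\xi)^2. \tag{6}$$
When $M_p$ is doubly stochastic, the coordinates of the right side sum to $\xi^\top(I-M_p^\top M_p)\xi$, the SV error form of [APPSV23]. The coordinatewise version telescopes for arbitrary programs, as we now show.

For $S\subseteq\{p,\dots,N\}$, let $Y_{p,S}=X_p\cdots X_Ne_1$, where $X_r=\Delta_r$ if $r\in S$ and $X_r=M_r$ otherwise. Let $Y_{N+1,\emptyset}=e_1$. For $S\subseteq\{p+1,\dots,N\}$, the vector $Y_{p+1,S}$ is independent of $\Delta_p$. So (6) gives
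$$\mathbb E[Y_{p,S}^2]+D\cdot\mathbb E[Y_{p,S\cup\{p\}}^2]=M_p\,\mathbb E[Y_{p+1,S}^2].$$
By backward induction on $p$,
$$\sum_{S\subseteq\{p,\dots,N\}}D^{|S|}\,\mathbb E[Y_{p,S}^2]=M_p\cdots M_Ne_1.$$
Every coordinate of the right side is at most 1.

If $S\ne S'$, then $(Y_{p,S})_u(Y_{p,S'})_u$ is linear in $\Delta_r$ for any $r$ in the symmetric difference of $S$ and $S'$, so it has mean zero. Since $H_p$ is a sum of vectors $Y_{p,S}$ over distinct sets of size $d$, the lemma follows. ∎

**Lemma 6.** Suppose that $R'=1$ and that any at most $2d$ entries of $T$ are jointly within statistical distance $\eta$ of uniform, where
$$\eta\le\tfrac12D^{-d}(6\Lambda)^{-2d}.$$
Then $T\circ V$ is $(t,\ \varepsilon_{\rm out}+3tRw\,D^{-d/2})$-local.

*Proof.* Use (3) with $m=d$. Each $\Delta_p$ is the average over $a\in\Gamma$ of the matrices $B_p(T(z_p,a))-M_p$, which have norm at most 2.

For $1\le|S|<d$, the entry $(P_S)_{11}$ is thus an average of functions that each depend on at most $d$ entries of $T$ and have absolute value at most $2^d$. Its uniform mean is zero. By (2), the expectation of the first sum in (3) has absolute value at most $2\eta(6\Lambda)^d\le D^{-d}$.

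Similarly, $(H_p)_u^2$ is a sum of at most $(3\Lambda)^{2d}$ terms. Each term is an average of functions that depend on at most $2d$ entries and have absolute value at most $4^d$. By Lemma 5,
$$\mathbb E[(H_p)_u^2]\le D^{-d}+2\eta(6\Lambda)^{2d}\le2D^{-d}.$$
The second sum in (3) equals $\sum_pe_1^\top\widehat M_1\cdots\widehat M_{p-1}H_p$. Its absolute value is at most $\sum_{p,u}|(H_p)_u|$, whose expectation is at most $\sqrt2\,Nw\,D^{-d/2}$.

Hence $|\mathbb EF(T)|\le3tRw\,D^{-d/2}$. Apply Lemma 3. ∎

## 5. A reusable table with short rows

**Lemma 7.** For positive integers $\iota,t,K,q$, there is a family of tables
$$\mathrm{Core}_h:\{0,1\}^\iota\to(\{0,1\}^q)^{2^q},\qquad |h|=O\bigl(t(\iota+4^qw\log w)+K\bigr),$$
each sampled with $O(K+\log|h|)$ random bits, such that $\mathrm{Core}_h$ is $(t,2^{-K})$-local for all but a $2^{-K}$ fraction of the strings $h$. A row is computable in time $\mathrm{poly}(|h|)$.

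*Proof.* Let $\ell$ be the least number of the form $2\cdot3^a$ that is at least $\max\{\iota,q2^q\}$. The polynomial $X^\ell+X^{\ell/2}+1$ is irreducible over $\mathbb F_2$, so we can compute in $\mathbb F_{2^\ell}$.

Put $m=t\ell$. A string $\rho\in\{0,1\}^m$ specifies a polynomial of degree less than $t$ over this field. Let $Z_\rho(x)$ be its value at $x$, truncated to $q2^q$ bits. For uniform $\rho$, any $t$ rows of $Z_\rho$ are independent and uniform. Thus $\mathbb E_\rho\varphi(Z_\rho)=\mathbb E\varphi(U)$ for every $t$-test $\varphi$.

There are at most $2^w\cdot w^{w4^q}$ programs of length $2^q$ over $\{0,1\}^q$. So the number of $t$-tests is at most $2^J$, where
$$J=t\bigl(1+\iota+2\cdot4^qw\lceil\log w\rceil\bigr).$$

Apply Fact A with $H=2m+J+K+1$. For $h\in\{0,1\}^H$, define $\mathrm{Core}_h=Z_{\mathrm{Ext}(h,\tau)}$, where $\tau$ is a uniform extractor seed.

Fix a test $\varphi$. Fewer than $2^{2m}$ strings $h$ satisfy
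$$\mathbb E\varphi(\mathrm{Core}_h)>\mathbb E\varphi(U)+2^{-K},$$
since otherwise the uniform distribution on these strings would contradict Fact A. The same holds for deviations in the other direction. By a union bound over all tests, the fraction of bad $h$ is at most $2^{J+1+2m-H}=2^{-K}$. ∎

A good $h$ works for all tests, including tests that depend on $h$. This is what allows us to reuse it.

## 6. Proof of Theorem 2

Implicit constants in this section may depend on $C$.

### Parameters

For $j\ge0$, put
$$b_j=q2^j,\qquad \Sigma_j=\{0,1\}^{b_j},\qquad R_j=2^{b_j}.$$
Thus $R_{j+1}=R_j^2$. Let $I\ge0$ be least with $b_I\ge\log n$, and write $L=b_I$. Then $\log n\le L\le2\log n$.

Let $k$ be the least positive multiple of $L$ that is at least $\log(1/\varepsilon)$, so $k=O(\log(n/\varepsilon))$. Set
$$c=\lceil\log(120+32C)\rceil,\qquad K=2^ck,\qquad t=2k/q,\qquad \iota^*=2^{c+2}L.$$
For $0\le i<I$, set
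$$g_i=\left\lfloor\frac{\min\{i,\,I-i\}}2\right\rfloor,\qquad d_i=\frac{k}{b_{i+g_i}},\qquad j_i=i+g_i+c.$$
Since $i+g_i\le(I+i)/2\le I$, each $d_i$ is a positive integer. Moreover,
$$2d_i\le t,\qquad j_i\le I+c,\qquad d_ib_{j_i}=K,\qquad \sum_{i<I}2^{-g_i}\le2\sum_{m\ge0}2^{-\lfloor m/2\rfloor}=8. \tag{7}$$

Apply Lemma 7 with parameters $\iota^*,t,K,q$. This gives
$$|h|=O\bigl((k/q)(\log n+4^qw\log w)\bigr),$$
as required. Also $\log|h|=O(K)$, so sampling $\mathrm{Core}_h$ takes $O(K)$ bits.

Fix any $h$ for which $\mathrm{Core}_h$ is $(t,2^{-K})$-local. This excludes at most a $2^{-K}\le\varepsilon$ fraction of strings. All remaining randomness belongs to $\sigma$.

### Construction

We define tables
$$T^\iota_{i,j}:\{0,1\}^\iota\to\Sigma_j^{R_i}\qquad(0\le i\le I,\quad 0\le j\le I+c).$$
In each composition, the two tables use disjoint parts of $\sigma$. As $h$ is fixed, they are independent.

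1. $T^\iota_{0,0}$ is a fresh sample of $\mathrm{Core}_h$, with indices padded by zeros to length $\iota^*$.

2. $T^\iota_{0,j+1}=A\circ T^\iota_{0,j}$. Here $A:\{0,1\}^\iota\times[R_0]\times\Sigma_j\to\Sigma_{j+1}$ is sampled by Fact B so that any $16K$ of its bits are jointly $2^{-45K}$-close to uniform.

3. $T^\iota_{i+1,j}=T^{\iota'}_{i,j}\circ T^\iota_{i,j_i}$, where $\iota'=\iota+b_i+b_{j_i}$. Here we identify $\{0,1\}^\iota\times[R_i]\times\Sigma_{j_i}$ with $\{0,1\}^{\iota'}$.

The table $T^0_{I,0}$ has a single row, of length $R_I\ge n$. The output $G(h,\sigma)$ consists of the first bit of each of its first $n$ symbols.

Rule 1 requires $\iota\le\iota^*$. Along any branch of the recursion from $T^0_{I,0}$, each level $i$ increases $\iota$ at most once. Since $b_{j_i}\le2^cL\,2^{-(I-i)/2}$, every table $T^\iota_{i,j}$ that occurs has
$$\iota\le\sum_{i<I}(b_i+b_{j_i})\le L+2^cL\sum_{m\ge1}2^{-m/2}\le\iota^*.$$

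### Error at level 0

We claim that every $T^\iota_{0,j}$ is $(t,2^{1-K})$-local.

Apply Lemma 6 to rule 2 with
$$D=2^{b_j},\qquad d=4K/b_j,\qquad \Lambda=4^{b_j}.$$
The hypotheses hold for the following reasons.

- The number $d$ is an integer, because $b_j$ divides $K$ for $j\le I+c$.
- We have $tR_0/d\le2^qb_j\le\Lambda$.
- Any $2d$ entries of $A$ contain $2d\cdot2b_j=16K$ bits.
- Since $6\Lambda\le2^{5b_j}$, we have $\frac12D^{-d}(6\Lambda)^{-2d}\ge2^{-44K-1}\ge2^{-45K}$.

Each use of rule 2 therefore adds at most $3t2^qw\,2^{-2K}$ to the error. There are at most $I+c\le K$ uses. Also $t\le K$, $\ 2^qw\le2^{(C+1)k}\le2^{K/32}$, and $K\ge120$. The total added error is at most
$$3K^2\,2^{K/32}\,2^{-2K}\le2^{-K}.$$
Together with the error $2^{-K}$ of $\mathrm{Core}_h$, this proves the claim.

### Error at higher levels

Define
$$\varepsilon_0=2^{1-K},\qquad W_i=2^{(14+4C)\,k\,2^{-g_i}},\qquad \varepsilon_{i+1}=4W_i\,\varepsilon_i.$$
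We show by induction on $i$ that every $T^\iota_{i,j}$ in the construction is $(t,\varepsilon_i)$-local.

Apply Lemma 4 to rule 3 with $d=d_i$. By (7) and the induction hypothesis, the inner table is $(2d_i,\varepsilon_i)$-local, and $D^{-d_i}=2^{-K}\le\varepsilon_i$. Take
$$\Lambda=tR_i/d_i=2^{1+i+g_i}R_i\le2^{3b_i},$$
where we used $1+i+g_i\le1+2i\le2b_i$. Then
$$\log(9\Lambda w^2)\le4+3b_i+2Cq\le(7+2C)b_i.$$
Since $d_ib_i=k2^{-g_i}$, it follows that $(9\Lambda w^2)^{2d_i}\le W_i$. The error of the composition is thus at most $\varepsilon_i+2W_i\varepsilon_i\le\varepsilon_{i+1}$, which completes the induction.

Using (7) and $I\le k$, we obtain
$$\log\varepsilon_I\le1-K+2I+8(14+4C)k\le-K+(115+32C)k\le-k.$$
So $T^0_{I,0}$ is $(t,\varepsilon)$-local.

A binary program of length $n$ can be viewed as a program of length $R_I$ over $\Sigma_0$ that ignores the unused bits and symbols. It is then a 1-test of $T^0_{I,0}$. Hence $G(h,\cdot)$ is an $\varepsilon$-PRG for width $w$.

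### Seed length

Each table $A$ in rule 2 has $2^{O(K)}$ bits, because $\iota\le\iota^*\le4K$ and $q,b_j\le K$. By Fact B its seed has $O(K)$ bits. Thus $T^\iota_{0,j}$ uses $O(K(j+1))$ random bits.

Unfolding rule 3 gives a complete binary tree of depth $I$ whose leaves are level-0 tables. An inner child inherits the alphabet of its parent. The outer child of a node at level $i+1$ has alphabet $\Sigma_{j_i}$, and passes it down to exactly one leaf. There are $2^{I-1-i}$ nodes at level $i+1$. The one remaining leaf has the root's alphabet $\Sigma_0$.

Since $j_i\le2i+c$,
$$|\sigma|=O(K)\Bigl(1+\sum_{i<I}2^{I-1-i}(2i+c+1)\Bigr)=O(K2^I)=O\!\left(\frac{\log n\cdot\log(n/\varepsilon)}q\right).$$

### Running time

One symbol of a composed table is computed from one symbol of the outer table, followed by one symbol of the inner table. One output bit therefore needs $2^I\le2\log n$ symbols of level-0 tables. Each of these needs one row of $\mathrm{Core}_h$ and at most $I+c$ entries of tables from Fact B. The total time is $\mathrm{poly}(|h|+|\sigma|)$. This proves Theorem 2. ∎

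## 7. Two further consequences

**Larger alphabets.** Using $T^0_{I,I}$ in place of $T^0_{I,0}$ adds only $O(KI)=O(K2^I)$ seed bits. So Theorems 1 and 2 hold with the same bounds for programs over any alphabet $\{0,1\}^b$ with $b\le\log n$.

**Longer descriptions.** Take $q=\lceil\sqrt{\log n}\rceil$ and $\varepsilon=1/n$ in Theorem 2. With high probability, a random string of length $2^{O(\sqrt{\log n})}$ then describes a PRG with seed length $O(\log^{3/2}n)$ for all programs of width $2^{O(\sqrt{\log n})}$. Unlike the generator of Theorem 1, this one is not explicit, because its description is too long to include in the seed.
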